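\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cora}{Corollary A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{CAT(0) free-by-cyclic groups are virtually special}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a free-by-cyclic group virtually embeds in a right-angled Artin group if and only if it acts properly by semisimple isometries on a complete CAT(0) space. In particular, every CAT(0) free-by-cyclic group is virtually special, whatever the growth of its monodromy. This answers a question of Brady and Soroko.
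\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Embedding a group in a right-angled Artin group (RAAG) has become one of the main ways of understanding it. We call a group \emph{virtually special} if a subgroup of finite index embeds in a finitely generated RAAG. Haglund and Wise~\cite{HW} obtained such embeddings from cube complexes, and Agol~\cite{Ag} proved that all cubulated hyperbolic groups have them. For $3$--manifolds the outcome is a geometric criterion: by~\cite{Ag,Wbook,Liu,PW}, a closed aspherical $3$--manifold has virtually special fundamental group exactly when it carries a non-positively curved metric.

This paper establishes the corresponding criterion for free-by-cyclic groups $F\rtimes_\phi\Z$, where $F$ is free of finite rank.

Hagen and Wise~\cite{HagW} cubulated the hyperbolic groups of this form, which are therefore virtually special. Gersten's group~\cite{Ger} has no proper semisimple action on a CAT(0) space and is not virtually special, although Wise has recently shown that it is linear~\cite{Wtub}. Brady and Soroko~\cite{BS} constructed virtually special examples with polynomial growth of every degree, and asked whether all CAT(0) free-by-cyclic groups are virtually special. Wu and Ye~\cite{WY} confirmed this for those which are tubular with one vertex. For exponential growth, Dahmani and Krishna~\cite{DK} built improper actions on cube complexes when the monodromy is fully irreducible and atoroidal relative to a free factor system. We answer the question in general.

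\begin{thma}
A free-by-cyclic group is virtually special if and only if it acts properly by semisimple isometries on a complete CAT(0) space.
\end{thma}

\begin{cora}
Every CAT(0) free-by-cyclic group virtually embeds in a RAAG. Hence it is linear over $\Z$, is virtually residually torsion-free nilpotent, and acts freely on a locally finite, finite-dimensional CAT(0) cube complex.
\end{cora}

The cubical action cannot always be made cocompact, even virtually~\cite{WY}. For this reason the specialness theorems of Groves--Manning~\cite{GM2} and Oreg\'on-Reyes~\cite{OR}, which concern proper cocompact actions, do not apply. We replace them by the following result. An action of a relatively hyperbolic group on a CAT(0) cube complex is \emph{relatively geometric}~\cite{EG} if it is cocompact, the peripheral subgroups are elliptic, and each cube stabilizer is finite or has finite index in a conjugate of a peripheral subgroup.

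\begin{thmb}
Let $G$ be hyperbolic relative to finitely many finitely generated virtually special subgroups. If $G$ acts relatively geometrically on a CAT(0) cube complex, then $G$ is virtually special.
\end{thmb}

\bigskip
Here is an outline of the paper.

Section~2 collects facts about right-angled groups. Its main consequence is that a graph of groups with abelian edge groups is virtually special once it maps to a virtually special group injectively on the vertex groups (Proposition~\ref{prop:closure}).

In section~3 we build such maps by matching homomorphisms defined on finite index subgroups of the vertex groups, and deduce a combination theorem for cyclic edge groups (Proposition~\ref{prop:cyclic}). Our use of involutions there is an algebraic version of the turning of walls of Hsu and Wise~\cite{HsW}.

Section~4 shows how to prescribe, and how to cancel, the values of virtual cohomology classes on hyperbolic isometries of a tree.

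Section~5 treats polynomial growth. For linear growth we solve a system of matching equations, in the spirit of the constructions of horizontal surfaces in graph manifolds~\cite{Liu,PW}. This is the only place where the CAT(0) hypothesis is used. Higher growth imposes no further condition.

In section~6 we construct the embedding needed for Theorem~B, and in section~7 we prove Theorem~A. The induction over free factor systems there follows the one used for hyperbolic groups by Dahmani, Krishna and Mutanguha~\cite{DKM}.

Section~8 contains the solution of the matching equations, and section~9 lists two questions.

\section{Preliminaries on right-angled groups}

Virtual specialness passes to subgroups, finite index overgroups and finite direct products. Right-angled Coxeter groups (RACGs) are virtually special~\cite{HW2}, and every RAAG embeds in a RACG~\cite{DJ}. A subgroup of a RACG is \emph{standard} if it is generated by some of the generators.

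\begin{lem}\label{lem:chain}
Let $u_0y_1u_1\cdots y_ku_k$, $k\ge1$, be a word in the generators of a RACG. Suppose that the $y_i$ are generators, that $y_i$ and $y_{i+1}$ do not commute, and that $y_i$ occurs in neither $u_{i-1}$ nor $u_i$. Then the word represents a nontrivial element.
\end{lem}
\begin{proof}
A trivial word can be emptied by swapping adjacent commuting letters and deleting squares of letters. The first $y_i$ to be deleted would cancel with a letter lying beyond $y_{i-1}$ or $y_{i+1}$. Neither of the two can be moved past that letter.
\end{proof}

Let $\Gamma$ be either a RAAG acting on the universal cover of its Salvetti complex, or a \emph{cubulated} hyperbolic group, that is, one acting properly and cocompactly on a CAT(0) cube complex. By~\cite{Ag} and~\cite{Sh}, every product of finitely many convex-cocompact subgroups of $\Gamma$ is separable, i.e.\ closed in the profinite topology. In the hyperbolic case all quasiconvex subgroups are convex-cocompact~\cite{SW}. Distances are combinatorial, and distances to a hyperplane are measured to its carrier.

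\begin{lem}\label{lem:sep}
Consider finitely many $\Gamma$--orbits of hyperplanes and convex subcomplexes with cocompact stabilizers. For every $M$ there is a finite index normal subgroup $\Gamma'$ with the following property. If $C,C'$ belong to these orbits, $g\in\Gamma'$, and $d(C,C'),d(C,gC')\le M$, then $gC'=kC'$ for some $k\in\Stab(C)$.
\end{lem}
\begin{proof}
There are finitely many orbits of pairs $(C,C')$ at distance at most $M$. For each, $\{g\mid d(C,gC')\le M\}$ is a finite union of double cosets $\Stab(C)g\Stab(C')$. Choose $\Gamma'$ to miss those which do not contain $1$.
\end{proof}

In particular $d(C,gC')=d(C,C')$, and $gC'$ equals or crosses $C$ only if $C'$ does.

Let $R$ be a RAAG and $S$ the universal cover of its Salvetti complex. Given $r$ and a finite index normal subgroup $R'$, we call the $R'$--orbits of hyperplanes \emph{types}. Two vertices or hyperplanes are \emph{remote} if their $R'$--orbits are more than $r$ apart.

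\begin{lem}\label{lem:sparse}
For every $r$ there is an $R'$ with the following property. Let $a,b$ be vertices with $d(a,gb)\le r$ for some $1\ne g\in R'$. Then there is an edge path from $a$ to $b$ with $k\ge1$ marked edges, dual to $h_1,\dots,h_k$, such that consecutive terms of $a,h_1,\dots,h_k,b$ are remote, and the type of $h_i$ does not occur in the two unmarked subpaths next to the $i$-th marked edge.
\end{lem}
\begin{proof}
Let $\delta=\dim S$. Apply Lemma~\ref{lem:sep} to vertices and hyperplanes with $M=\delta(2r+4)+r$. Then $d(b,gb)>M$, so $d(a,b)>\delta(2r+4)$. By Dilworth's theorem, any $m$ hyperplanes separating $a$ from $b$ contain a nested chain of length at least $m/\delta$. Take a longest chain separating $a$ from $b$. Choose $h_1,\dots,h_k$ in it so that between consecutive terms of $a,h_1,\dots,h_k,b$ there are at least $r+1$ and at most $2r+2$ members of the chain. The distance between consecutive terms then lies in $(r,M]$, so they are remote.

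From $a$ take a shortest path to the carrier of $h_1$, cross $h_1$, move along its carrier, take a shortest bridge to the carrier of $h_2$, and so on. Distinct hyperplanes within distance $M$ have distinct types. A hyperplane crossing $h_{i-1}$ does not have the type of $h_i$, by remoteness. This gives the last assertion.
\end{proof}

Call $p\in R$ \emph{pure} if it is not a proper power and the support of its cyclic reduction is not a join. Every abelian subgroup $E\le R$ lies in a group $\widehat E=\langle p_1\rangle\times\dots\times\langle p_s\rangle$ with the $p_i$ pure. The groups $\widehat E$ and $\langle p_i\rangle$ are convex-cocompact. Pure elements generating distinct subgroups have axes crossing only finitely many common hyperplanes. See~\cite[\S3]{Fio} for these facts.

\begin{lem}\label{lem:ab}
Let $E,E'\le R$ be abelian.
\begin{itemize}
\item[(i)] The product $EE'$ is separable.
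\item[(ii)] There are a finite index subgroup $R'$, a homomorphism $f$ from $R'$ to a RACG, and a standard subgroup $W_0$ with $f^{-1}(W_0)=E\cap R'$.
\end{itemize}
\end{lem}
\begin{proof}
List the pure generators $p_i$ of $\widehat E$ and $\widehat E'$ without repeating cyclic subgroups. Choose a hyperplane $h_i$ crossing the axis of $p_i$ and no other of these axes. Apply Lemma~\ref{lem:sep} to hyperplanes and the convex hulls of the axes. The hyperplanes of the type of $h_i$ which cross the axis of $p_i$ are then $\langle p_i\rangle$--translates of $h_i$, and none crosses another axis. Counting crossings with signs shows that suitable powers $p_i^N$ are linearly independent in $H_1(R';\Q)$.

(i) It is enough to treat finite index subgroups of $E$ and $E'$. So assume that they lie in the subgroups $\widehat E_0,\widehat E_0'$ of $N$-th powers. The set $\widehat E_0\widehat E_0'$ is separable. By independence, an element of it lies in $EE'$ exactly when its class in $H_1(R')$ lies in the sum of the images of $E$ and $E'$. This is a closed condition.

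(ii) Let $C$ be a cocompact convex subcomplex for $\widehat E$, and apply Lemma~\ref{lem:sep} also to $C$. Take one Coxeter generator for each type, two of them commuting if they have crossing representatives. As in~\cite{HW}, reading types along paths from a vertex of $C$ defines a homomorphism on $R'$, and geodesics have reduced labels. An edge leaving $C$ has a type which does not cross $C$. So the types crossing $C$ generate a standard subgroup with preimage $\Stab(C)\cap R'$. By (i) we may shrink $R'$ so that this is $\widehat E\cap R'$ and so that $(\widehat E\cap R')/(E\cap R')$ is torsion-free. By independence there is then a homomorphism $R'\to\Z^k\le D_\infty^k$ whose kernel meets $\widehat E$ in $E\cap R'$. Take the product of the two homomorphisms.
\end{proof}

It follows that double cosets of abelian subgroups are separable in every virtually special group.

\begin{prop}\label{prop:closure}
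Let $G$ be the fundamental group of a finite graph of groups with abelian edge groups. If some homomorphism from $G$ to a virtually special group is injective on the vertex groups, then $G$ is virtually special.
\end{prop}
\begin{proof}
Let $T$ be the subdivided Bass--Serre tree. Pull Lemma~\ref{lem:ab}(ii) back to $G$ for one edge in each $G$--orbit, pass to a common finite index normal subgroup $G'$, and take the product of the resulting homomorphisms and their conjugates under coset representatives. Include the given homomorphism as a further factor. We obtain a homomorphism $f$ from $G'$ to a RACG $W$ which is injective on vertex stabilizers. For one edge $e$ in each $G'$--orbit we also obtain a standard subgroup $W_e$ with $f^{-1}(W_e)\cap G'_v=G'_e$ at both endpoints $v$ of $e$.

Form a RACG $W^+$ by amalgamating $W$ with the groups $W_e\times\langle z_e\mid z_e^2\rangle$ along the $W_e$. Put $z(ge)=f(g)z_ef(g)^{-1}$ and $f^+(g)=z(e_1)\cdots z(e_k)f(g)$, where $e_1\cdots e_k$ is the geodesic from a base vertex $v_0$ to $gv_0$. This is a homomorphism $G'\to W^+$. Adjacent edges in one orbit differ by an element of the stabilizer of their common vertex. Hence the expression for $f^+(g)$ is reduced in the amalgam, and $f^+$ is injective.
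\end{proof}

\section{Virtual homomorphisms}

\subsection{Profiles}

\begin{defi} (Germs and profiles)
A \emph{virtual homomorphism} from a finitely generated group $A$ to a group $W$ is a homomorphism $\rho\colon A\to W\wr\Sym(\Omega)$, where $\Omega$ is a finite set of \emph{sheets}. The stabilizer of a sheet $\omega$ receives a homomorphism $\rho_\omega$ to $W$. The \emph{germ} of $\omega$ on an abelian subgroup $E$ is the restriction of $\rho_\omega$ to $E$, up to conjugation in $W$ and passage to finite index subgroups. The \emph{profile} of $\rho$ on $E$ is the multiset of nontrivial germs. If $W=\Q$ we speak of a \emph{virtual class} $\beta$. Its germ on $\langle g\rangle$ is the \emph{slope} $\beta_\omega(g^n)/n$, and it \emph{vanishes on $g$} if all these slopes are zero.
\end{defi}

A homomorphism defined on a finite index subgroup induces a virtual homomorphism. Disjoint union adds profiles. To \emph{refine} $\rho$ is to multiply $\Omega$ by a finite $A$--set, which multiplies all profiles by a constant. We allow positive rational multiplicities in disjoint unions and clear denominators at the end.

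Let $\alpha$ be a germ $c^N\mapsto w$ and $\beta$ a virtual class. Refine $\beta$ until it takes values in $N\Z$, and compose with $N\mapsto w$. We call the resulting virtual homomorphism $\alpha^\beta$. It turns the slope $j$ into the germ $\alpha^j$.

\begin{lem}\label{lem:glue}
Let $G$ be the fundamental group of a finite graph of groups with finitely generated free abelian edge groups. Suppose that for all sufficiently divisible $n$, each vertex group has a finite quotient whose kernel meets every incident edge group $E$ in $nE$. Let $\rho_v$ be virtual homomorphisms from the vertex groups to $W$ whose profiles agree on each edge. Then, after adding trivial sheets, refining and conjugating, they extend to a virtual homomorphism of $G$.
\end{lem}
\begin{proof}
Add trivial sheets until all the $\rho_v$ have equally many sheets. Choose $n$ so that each $nE$ fixes all sheets and equal germs have conjugate restrictions to $nE$. Refine by multiples of the regular actions of the given quotients, all of the same size. The restriction of $\rho_v$ to $E$ is now the disjoint union of its germs induced from $nE$. So the two restrictions to each edge group are conjugate in the wreath product.
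\end{proof}

The hypothesis on quotients holds if the edge groups are cyclic and a homomorphism $\chi\colon G\to\Z$ sends their generators to $1$.

\subsection{Slow germs}

A germ on $\langle c\rangle$ is \emph{$\eps$--slow} if it sends some $c^n$, $n>0$, to a product of at most $\eps n$ elements of order at most $2$.

\begin{lem}\label{lem:slow}
Let $A$ be finitely generated and virtually special, and let $\eps>0$. There is an injective virtual homomorphism from $A$ to a RACG whose germs on finitely many given elements are all $\eps$--slow.
\end{lem}
\begin{proof}
Let a finite index normal subgroup $A_1$ embed in a RAAG $R$, and take $R'$ from Lemma~\ref{lem:sparse}. Let $W$ have the types as generators, commuting unless they are remote. Reading types along paths defines a homomorphism $R'\to W$, which is injective by Lemmas~\ref{lem:chain} and~\ref{lem:sparse}. A path of length $l$ is labeled by a product of $\lceil l/r\rceil$ elements of order at most $2$. There is an $L$, independent of $r$, such that for each given $c$ and sufficiently divisible $n$, every $A$--conjugate of $c^n$ moves some vertex of $S$ by at most $Ln$. Take $r>L/\eps$ and induce from $A_1\cap R'$.
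\end{proof}

\begin{lem}\label{lem:command}
Let $\Gamma$ be a cubulated hyperbolic group, $a\in\Gamma$ of infinite order, and $\mathcal B\subset\Gamma$ finite. Suppose that no nontrivial power of $a$ is conjugate to its inverse or to a power of an element of $\mathcal B$. Then there is $\eps>0$ such that, for every group $W$ and every nontrivial $\eps$--slow germ $\alpha$ from $\langle a\rangle$ to $W$, some virtual homomorphism has profile a positive multiple of $\{\alpha\}$ on $a$ and empty profile on each element of $\mathcal B$.
\end{lem}
\begin{proof}
Choose a cocompact convex subcomplex for each conjugacy class of maximal two-ended subgroups containing $a$ or an infinite order element of $\mathcal B$. Call their translates \emph{lines}, and let $Z$ be the line of $a$. Distinct lines have uniformly bounded coarse intersections. Let $\Gamma_0$ be a torsion-free normal subgroup of finite index, $H$ a hyperplane separating the ends of $Z$, and $K=\Stab_{\Gamma_0}(H)$. The coarse intersection of $H$ and $Z$ is bounded, and $K\cap\Stab(Z)=1$. Take $l$ large, with $a^l\in\Gamma_0$ central in $\Stab(Z)$. Put $H_i=a^{il}H$ and $K_i=a^{il}Ka^{-il}$.

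A reduced word in $\langle a^l\rangle*K$ gives a path which alternates between long segments in translates of $Z$ and segments in translates of $H$ joining distinct lines. All overlaps are bounded independently of $l$. So for large $l$ these paths are uniform quasigeodesics, as in the ping-pong argument of~\cite{Git}. Thus $\Lambda_0=\langle a^l\rangle*K$ is a quasiconvex subgroup. Moreover, a geodesic between distinct $\Lambda_0$--translates of $H$ follows each intermediate translate of $Z$ for a distance tending to infinity with $l$. Fixing a large $l$, we conclude that:
\begin{itemize}
\item distinct $\Lambda_0$--translates of $H$ are disjoint, and those crossing $Z$ are the $H_i$;
\item a line crossed by $H_i$ and by another $\Lambda_0$--translate of $H$ belongs to $K_iZ$.
\end{itemize}

Put $\eps=1/l$. Then $\alpha$ has the form $a^{kl}\mapsto s_1\cdots s_k$ with $s_i^2=1$. Let $\Lambda$ be the kernel of the map $\Lambda_0\to\Z/k$ with $a^l\mapsto1$ and $K\mapsto0$. Let $U$ be the set of $g\in\Gamma$ for which one of the following holds, with $i,j\in\{1,\dots,k\}$:
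\begin{enumerate}
\item $gH_j$ equals or crosses $H_i$, where $i\ne j$;
\item $gH_j$ crosses $Z$ but is not an $H_{j'}$ with $j'\equiv j\pmod k$;
\item $H_i$ and $gH_j$, where $i\ne j$, cross a common line outside $K_iZ$.
\end{enumerate}
The set $U$ is a finite union of products of cosets of quasiconvex subgroups, and it misses $\Lambda$. So $\Lambda U$ is separable and does not contain $1$. Hence some finite index subgroup $B\supset\Lambda$ misses $U$.

Label the edges dual to $BH_i$ by $s_i$ and all other edges by $1$. By (1) this defines a homomorphism $B\to W$, and by (2) its germ on $a$ is $\alpha$. The germ is also $\alpha$ on every conjugate of $a$ whose line is in $BZ$. By (3) any other line carries at most one of the labels $s_i$, so its stabilizer has finite image. Now induce to $\Gamma$.
\end{proof}

\begin{prop}\label{prop:cyclic}
Let $G$ be the fundamental group of a finite graph of finitely generated virtually special groups, in which each edge $e$ identifies an element $t_e$, its \emph{source}, with an element $c_e$, its \emph{target}. Suppose that some $\chi\colon G\to\Z$ sends every $t_e$ to $1$, and that for each $e$:
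\begin{itemize}
\item[(a)] the vertex group of $t_e$ has a virtual class which vanishes on all the targets in it but not on $t_e$;
\item[(b)] the vertex group of $c_e$ maps onto a cubulated hyperbolic group in which $a=c_e$, and the set $\mathcal B$ of its other sources and targets, satisfy the hypothesis of Lemma~\ref{lem:command}.
\end{itemize}
Then $G$ is virtually special.
\end{prop}
\begin{proof}
Scale the class $\beta_e$ in (a) so that $1$ is one of its slopes on $t_e$. Let $J\ge1$ bound the absolute values of the slopes of these classes on all sources. Let $\eps$ work in Lemma~\ref{lem:command} for all the quotients in (b). By Lemma~\ref{lem:slow}, choose injective virtual homomorphisms from the vertex groups to one RACG, with $(\eps/J)$--slow germs on all sources and targets.

For each germ $\alpha$ in the profile on $c_e$, add $\alpha^{\beta_e}$ at the vertex of $t_e$. This does not change the profile on any target. The profile on each $t_e$ now contains the profile on $c_e$, and the excess consists of $\eps$--slow germs. By (b) we can add these germs to $c_e$ without changing any other profile. Apply Lemma~\ref{lem:glue} and Proposition~\ref{prop:closure}.
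\end{proof}

\section{Virtual classes and axes in trees}

\begin{lem}\label{lem:affine}
Consider finitely many distinct simple cycles in a finite graph, and a prime $p$. For arbitrarily large powers $q$ of $p$ there is a finite regular cover in which each cycle has exactly $q$ lifts, and in which every linear relation among the homology classes of the lifts has a constant coefficient on the lifts of each cycle.
\end{lem}
\begin{proof}
Choose an integral $1$--cochain $\psi$ which is nonzero on every cycle. Let $d$ be a large prime, $q=p^d$ and $n=(q-1)/(p-1)$. All prime factors of $n$ are at least $d$. Let $\zeta\in\mathbb F_q^\times$ have order $n$. Assign to each edge $e$ the element $x\mapsto\zeta^{\psi(e)}x+b_e$ of $\Pi=\mathbb F_q\rtimes\langle\zeta\rangle$, and take the corresponding $\Pi$--cover. The holonomy of a cycle has order $n$ and a unique fixed point, so each cycle has $q$ lifts.

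Consider two of the cycles through a common edge, based at that edge. One contains an edge missing from the other, so equality of their fixed points is a proper linear condition on $(b_e)$. For large $q$ we can avoid all these conditions. The holonomy groups $C_1,\dots,C_m$ of the cycles through any given edge then meet pairwise trivially.

Over this edge, a relation reads $\sum_j\pm r_j=0$, where $r_j$ is a $C_j$--invariant function on $\Pi$. The nontrivial irreducible representations of $\Pi$ are characters of $\langle\zeta\rangle$, which have no $C_j$--invariants, and the constituents of the space $V$ of functions of sum zero on $\mathbb F_q$. Let $P_j$ be the orthogonal projection of $V$ onto the $C_j$--invariants. The character of $V$ is $q-1$ at the identity and at most $0$ elsewhere. Hence for $j\ne k$,
\[
\|P_jP_k\|^2\le\operatorname{tr}(P_jP_k)\le(q-1)/n^2 .
\]
For large $q$ the spaces of invariants are therefore independent, and every $r_j$ is constant.
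\end{proof}

Dually, any rational numbers assigned to the lifts, with sum zero over each cycle, are the values of a cohomology class.

For the rest of this section, $A$ is a finitely generated, torsion-free, virtually special group. It acts cocompactly and acylindrically on a tree $T$, without inversions and with abelian edge stabilizers. The set $\C$ is a finite union of conjugacy classes of hyperbolic elements, each generating the stabilizer of its axis, and $\C\cap\C^{-1}=\emptyset$. By an \emph{axis} we mean the axis of an element of $\C$.

\begin{lem}\label{lem:axes}
Every finite index normal subgroup $A_0$ contains a finite index subgroup $N\lhd A$ such that the axes immerse in $N\backslash T$, and every isometry between two axes which commutes with the projection to $N\backslash T$ is induced by an element of $A_0$.
\end{lem}
\begin{proof}
By acylindricity there is a $D$ such that distinct axes share fewer than $D$ edges. There are finitely many $A_0$--orbits of oriented segments of length $D$ in axes. It suffices to give segments in distinct orbits distinct images. We need only consider representatives with the same first edge $e$ and with last edges $e'$ and $ge'$, where $g\in A_0$. Then $g$ lies outside the separable set $\Stab_{A_0}(e)\Stab_{A_0}(e')$, and we choose $N$ so that this persists in $A/N$. Separability of edge stabilizers likewise prevents backtracking.
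\end{proof}

Thus the axes wind around finitely many primitive immersed loops in $N\backslash T$. By M.~Hall's theorem, all lifts of these loops to some finite cover of this graph are distinct simple cycles.

\begin{lem}\label{lem:noise}
Assign to each conjugacy class in $\C$ a finitely supported probability distribution on $\Q$ with rational weights and mean zero. There is a virtual class which vanishes on elliptic elements and whose slopes on each $c\in\C$ have the assigned distribution. Its slopes on finitely many given distinct elements of $\C$ can be made independent, as functions on the set of sheets.
\end{lem}
\begin{proof}
Cyclic subgroups are separable, so we can choose $A_0$ under which no two of the given elements are conjugate. By Lemma~\ref{lem:axes} we reach a finite graph in which they give distinct simple cycles. It is enough to realize the distribution on one cycle and zero on all the others. We can then add the resulting classes on the product of their sets of sheets, and induce to $A$.

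Write the distribution as that of a function $y$ on $\Z/p_1\times\dots\times\Z/p_s$, with $p_i$ prime. Then $y=y_1+\dots+y_s$, where $y_i$ depends on the first $i$ coordinates and has mean zero in the $i$-th. Apply Lemma~\ref{lem:affine} successively with $p=p_1,\dots,p_s$. At the $i$-th step divide the $q$ lifts of each cycle into $p_i$ equal groups and realize $y_i$.
\end{proof}

Given a virtual class and $c\in\C$, let \emph{$c$--equivalence} be the equivalence relation on sheets generated by having the same germ on the stabilizer of some edge of the axis of $c$.

\begin{prop}\label{prop:average}
Let $\beta$ be a virtual class. Suppose that for each $c\in\C$ the slopes on $c$ sum to zero over each $c$--equivalence class. Then some virtual class vanishes on $\C$ and has the same set of slopes as $\beta$ on every elliptic element.
\end{prop}
\begin{proof}
Let $A_0$ be the kernel of the action on the sheets $\Omega$, and take $N$ from Lemma~\ref{lem:axes}. Each primitive loop in $N\backslash T$ corresponds to a power $c^j\in A_0$ of some $c\in\C$, well defined up to $A_0$--conjugacy. Its \emph{value} on the sheet $\omega$ is $\beta_\omega(c^j)$. Values of lifts are multiplied by the degree. Let $\Gamma_1\to N\backslash T$ be a finite cover in which the lifts are simple cycles. Let $\Gamma_2\to\Gamma_1$ be given by Lemma~\ref{lem:affine} with $q$ large.

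We modify $\Gamma_2\times\Omega$. For each edge of $\Gamma_1$ and each pair $\omega\ne\omega'$ with equal germs on it, choose a lift $e$ to $\Gamma_2$. Cut $(e,\omega)$ and $(e,\omega')$ at their midpoints and reglue them crosswise. The number of choices does not depend on $q$, so we can arrange that no cycle of $\Gamma_2$ is cut for two of them. The result is a finite cover $\Gamma'$ of $N\backslash T$. Each lifted loop in $\Gamma'$ is an old cycle $(\gamma,\omega)$ or the concatenation of two old cycles $(\gamma,\omega)$ and $(\gamma,\omega')$.

Represent the $\beta_\omega$ by cocycles on a graph of spaces for $A_0$, chosen to coincide on an edge space whenever their germs there agree. Pulling back and regluing gives a virtual class $\beta'$ over $\Gamma'$, with the same slopes on elliptic elements. Its value on a concatenation is the sum of the two values, because the two arcs are closed in the space for $A_0$.

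Let $r$ be a homological relation among the lifted loops of $\Gamma'$. It is also a relation among the old cycles. So $r(\gamma,\omega)$ depends only on $\omega$ and on the image of $\gamma$ in $\Gamma_1$. The concatenations force it to be constant as $\omega$ ranges over an equivalence class for the corresponding axis. By hypothesis, $r$ therefore annihilates the values of $\beta'$. Hence these values are those of a class in $H^1(\Gamma';\Q)$. Subtract that class from $\beta'$.
\end{proof}

\section{Polynomially growing monodromy}

In this section $G=F\rtimes_\phi\Z$ acts properly by semisimple isometries on a complete CAT(0) space, $F\ne1$, and $\phi$ grows polynomially. Let $\chi\colon G\to\Z$ be the projection, and call $\chi(g)$ the \emph{height} of $g$. After passing to a power, $\phi$ is unipotent on homology. If $\phi$ has bounded growth in $\mathrm{Out}(F)$, then $G=F\times\Z$.

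\subsection{Linear growth}\label{sec:linear}

If $\phi$ grows linearly, then $G$ splits acylindrically over a finite bipartite graph as follows; see~\cite[\S5.2]{AM} and~\cite{KV}.
\begin{itemize}
\item A black vertex has group $G_v=F_v\times\langle t_v\rangle$, where $F_v\le F$ is non-abelian and finitely generated, and $\chi(t_v)=1$.
\item A white vertex has group $G_u=\langle a_u\rangle\times\langle t_u\rangle$, where $a_u\in F$ and $\chi(t_u)=1$.
\item An edge $e=(u,v)$ identifies $G_u$ with $\langle b_e\rangle\times\langle t_v\rangle$ by $a_u=b_e$ and $t_v=t_ua_u^{k_e}$. The $\langle b_e\rangle$ at $v$ are pairwise non-conjugate maximal cyclic subgroups of $F_v$. The integers $k_e$ at $u$ are distinct.
\end{itemize}
Lemma~\ref{lem:glue} applies to this splitting. Indeed, by Wise's omnipotence theorem~\cite{Womni}, for all sufficiently divisible $n$ there is a finite quotient of $F_v$ in which every $b_e$ has order $n$.

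Identify $(x,y)\in\Z^2$ with the homomorphism $G_u\to\Z$ given by $t_u\mapsto x$ and $a_u\mapsto y$. Its \emph{level} at $e=(u,v)$ is its value $x+k_ey$ on $t_v$. A family of finitely supported functions $\mu_u\colon\Z^2\to\Z_{\ge0}$ is \emph{balanced} if for each black $v$ and each $\xi\in\Z$ there are a number $N$ and $h\in\Hom(F_v,\Q)$ such that
\[
\sum_{x+k_ey=\xi}\mu_u(x,y)=N,\qquad\sum_{x+k_ey=\xi}y\,\mu_u(x,y)=h(b_e)\qquad\text{for all }e=(u,v).
\]
Points of positive weight are called \emph{atoms}. The next result is proved in section~\ref{sec:weights}.

\begin{prop}\label{prop:weights}
There are numbers $C$ and $\tau_v$ such that for every $K$ there is a balanced family, invariant under $(x,y)\mapsto(-x,-y)$, with the following properties.
\begin{itemize}
\item[(i)] All atoms have $|y|\le C$, and all points with $|x|\le K$, $|y|\le1$ are atoms.
\item[(ii)] Every positive level $\xi$ which occurs at $e=(u,v)$ is the level of an atom whose level $\xi'$ at each other edge $(u,v')$ satisfies $\xi'-\tau_{v'}<\xi-\tau_v$.
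\end{itemize}
\end{prop}

A balanced family is realized by virtual classes of the vertex groups. At a white vertex take the atoms with their multiplicities. At a black vertex, for each level $\xi$ with $N>0$, start with the homomorphism equal to $\xi$ on $t_v$ and to $h/N$ on $F_v$. Add to it a virtual class from Lemma~\ref{lem:noise}, applied to the Cayley tree of $F_v$, so as to obtain the required distribution of $y$ on each $b_e$. Give the result total weight $N$.

\begin{prop}\label{prop:linear}
If $\phi$ grows linearly, then $G$ is virtually special.
\end{prop}
\begin{proof}
Fix a black vertex $v$. Let $\eps$ work in Lemma~\ref{lem:command} for each $b_e\in F_v$, with $\mathcal B$ the set of the other $b_{e'}$. Take an injective virtual homomorphism $f$ from $F_v$ to a RACG with $\eps$--slow germs on the $b_e$. We extend virtual homomorphisms from $F_v$ to $G_v$ by killing $t_v$.

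Let $\alpha$ be a germ in the profile of $f$ on $b_e$. Take a balanced family with $K\ge|k_e|$. In the data to be realized at $v$ on the edge $e$ at level $0$, move one unit of weight from each of $y=1$ and $y=-1$ to $y=0$. This preserves the balance condition at $v$. Realize the data at all vertices, and replace each of these classes $\beta$ by $\alpha^\beta$. The profiles then agree on all edges, except that the germs $\alpha$ and $\alpha^{-1}$ are missing on the black side of $e$. Supply $\alpha^{-1}$ by Lemma~\ref{lem:command}.

Take the disjoint union over all pairs $(e,\alpha)$, and add $f$ at $v$. All profiles now agree. Lemma~\ref{lem:glue} gives a homomorphism from $G$ to a virtually special group which is injective on $F_v$. The product of these homomorphisms over all $v$, together with $\chi$, is injective on every vertex group. Apply Proposition~\ref{prop:closure}.
\end{proof}

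In an acylindrical action of $G$ on a tree, a hyperbolic element of height one generates the stabilizer of its axis. We say that the action has the \emph{vanishing property} if the following holds. Whenever $\C$ is a finite union of conjugacy classes of hyperbolic elements of height one, and $t\notin\C$ has height one, some virtual class vanishes on $\C$ but not on $t$. When $G$ is virtually special with abelian edge groups and $t$ is hyperbolic, Lemma~\ref{lem:noise} provides such a class. So only elliptic $t$ will need an argument.

\begin{prop}\label{prop:vanish}
The splitting above has the vanishing property.
\end{prop}
\begin{proof}
Up to the action of $G$, the axes of $\C$ make finitely many turns at black vertices. Realize the weights of Proposition~\ref{prop:weights}, with $K$ large, making the two edges of each such turn independent at each level. Lemma~\ref{lem:glue} gives a virtual class of $G$. Let $\beta_0$ be its disjoint union with its negative.

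Fix $c\in\C$. Let $v_i$, $i\in\Z$, be the black vertices of its axis, and $u_i$ the white vertex between $v_i$ and $v_{i+1}$. A sheet has an atom at each $u_i$ and a level $\xi_i$ at each $v_i$. We have $\xi_{i+1}=\xi_i+\Delta_iy$, where $y$ is the second coordinate of the atom and $\Delta_i\ne0$ is a difference of two of the $k_e$. Put $D=\gcd_i\Delta_i$. The residue of $\xi_i$ modulo $D$ does not depend on $i$, and is constant on $c$--equivalence classes.

Conversely, sheets with equal residues are equivalent. By independence, any two atoms at $u_{i-1}$ and $u_i$ with the same level at $v_i$ occur on a common sheet. So sheets with equal $\xi_i$ are equivalent, and each atom at $u_i$ links a level at $v_i$ to a level at $v_{i+1}$. By (ii), as long as the level is positive we can advance along the axis while decreasing $\xi_i-\tau_{v_i}$. The symmetric statement holds for negative levels. So every sheet is equivalent to one with $|\xi_i|\le C\max_j|\Delta_j|$ for some $i$. For large $K$, the atoms with $|y|\le1$ link all congruent levels in this range, at all positions.

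Let $D_*\ge2$ be a common multiple of the numbers $D$ for $c\in\C$. Let $\beta$ be the disjoint union of $m_j=D_*-|j|$ copies of $\beta_0+j\chi$, for $|j|<D_*$. For large $K$ these summands share atoms in every residue, so the $c$--equivalence classes of $\beta$ are again the residues. On each residue class modulo $D$ we have $\sum m_j=D_*^2/D$ and $\sum jm_j=0$. Hence the sum of the slopes of $\beta$ on $c$ over an equivalence class is a multiple of the sum of all slopes of $\beta_0$ on $c$, which is zero. Finally, $\beta$ does not vanish on any element of height one. Apply Proposition~\ref{prop:average}.
\end{proof}

\subsection{Higher growth}

We use two standard consequences of the train track theory of~\cite{BFH}; see also~\cite{KV}. First, every proper invariant free factor system has an invariant one-edge extension. Second, if $\phi$ grows faster than linearly, then $F$ has a nontrivial free splitting in which all periodic conjugacy classes are elliptic.

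Let $\A_1$ be the smallest free factor system carrying all periodic conjugacy classes. It is invariant, and $\phi$ grows at most linearly on its factors. Call an invariant free factor system an \emph{extension} of $\A$ if it contains $\A$ and the mapping torus of each of its factors is a graph of mapping tori of factors of $\A$, with cyclic edge groups generated by elements of height one. Let $\A_{j+1}$ be a maximal extension of $\A_j$. A one-edge extension of $\A_j$ cannot add a new cyclic factor, since that would be periodic. So it is an extension in our sense, and the sequence reaches $\{F\}$.

Call the mapping tori of the factors of $\A_j$ the \emph{groups of stage $j$}. Each has a preferred tree. For $j\ge2$ it is the tree of the extension. For $j=1$ it is the tree of section~\ref{sec:linear}, or a point in the case of a direct product.

\begin{lem}\label{lem:stages}
The splitting of each group of stage $j+1$ can be chosen so that each edge identifies a source $t_e$ with a target $c_e$, where, within each vertex group, the targets are hyperbolic, pairwise non-conjugate, and not conjugate to sources. This splitting is acylindrical.
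\end{lem}
\begin{proof}
Form a graph $\Delta$ with the same edges as the splitting. Its nodes are the conjugacy classes, in the vertex groups, of the height one generators of the edge groups. A cycle in $\Delta$ would give a hyperbolic element of $F$ commuting with an edge generator. Its conjugacy class would be periodic and not carried by $\A_1$. So $\Delta$ is a forest. By sliding edges we may replace a component by any tree on the same nodes.

Suppose that two nodes of a component are elliptic in the trees of their vertex groups. Slide so that an edge joins them. If $j\ge2$, adjoining this edge to the splittings of stage $j$ gives an extension of $\A_{j-1}$ larger than $\A_j$. If $j=1$, the edge generator commutes with a nontrivial element of $F$ at each end of the edge. The product of these two elements is periodic and not carried by $\A_1$. Both cases are impossible. So we can make each component a star with hyperbolic leaves. Take the centers as sources and the leaves as targets.

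At its target end, an edge stabilizer meets the other edge stabilizers trivially, because $\langle c_e\rangle$ is the stabilizer of an axis in the preceding tree. So paths of length three have trivial stabilizer.
\end{proof}

\begin{thm}\label{thm:poly}
Every group of every stage is virtually special, and its tree has the vanishing property. In particular $G$ is virtually special.
\end{thm}
\begin{proof}
For stage $1$ use Propositions~\ref{prop:linear} and~\ref{prop:vanish}. If the tree is a point, then $\C$ is empty and $\chi$ is the required class. Let $B$ have stage $j+1$, and assume the theorem for its vertex groups.

We check the hypotheses of Proposition~\ref{prop:cyclic}. Condition (a) is the vanishing property. For (b), apply Lemma~\ref{lem:axes} to a vertex group $A$ and the conjugates of its hyperbolic sources and targets. Divide $A$ by the subgroup generated by the vertex stabilizers of $N$. The quotient acts properly and cocompactly on the universal cover of $N\backslash T$, and elliptic elements have finite order in it. By the lemma, no nontrivial power of a target becomes conjugate to its inverse or to a power of another source or target. So $B$ is virtually special.

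Now let $\C$ and an elliptic $t$ be given in $B$. We may assume that $t$ lies in a vertex group $A$. Replacing a target by its source, we may assume that $t$ is not conjugate in $A$ to a target. Take a virtual class of $A$ which vanishes on the targets but not on $t$, together with its negative.

Each slope $\xi>0$ of this class on a source $t_e$ occurs as often as $-\xi$. Match these slopes by a multiple of a class from Lemma~\ref{lem:noise} on the vertex group of $c_e$. Choose its slopes to be uniform in $\{-\xi,0,\xi\}$ on $c_e$, zero on the other sources and targets, and independent on the two edges of each turn made by an axis of $\C$. Glue by Lemma~\ref{lem:glue}, then add the negative class and one zero sheet. Call the result $\beta$.

Let $c\in\C$. Take an edge $e$ of its axis, and let $e'$ be the other edge of the axis at the target end of $e$. By construction, every slope on the stabilizer of $e$ occurs on a sheet which has slope zero on the stabilizer of $e'$. So all sheets are $c$--equivalent. The slopes on $c$ sum to zero by symmetry, and Proposition~\ref{prop:average} gives the required class.
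\end{proof}

\section{Constructing an embedding from a relatively geometric action}\label{sec:rel}

Let $G$ act on $X$ as in Theorem~B. We may assume that the peripheral subgroups are infinite and proper. We shall embed a finite index subgroup of $G$ in a RACG.

\subsection{Cusps and fillings}

For each conjugate $Q$ of a peripheral subgroup, the \emph{cusp} $X_Q$ is the union of the cubes whose stabilizers have finite index in $Q$. It is finite, by cocompactness and almost malnormality. It is the fixed set of a finite index subgroup of $Q$, so it is convex. After a cubical subdivision, no cube meets two cusps. Vertices outside the cusps are \emph{regular}. Let $\cL_Q$ be the set of hyperplanes dual to edges with exactly one endpoint in $X_Q$. These do not cross $X_Q$, and two of them which cross do so in a square meeting $X_Q$.

For each peripheral $P$ choose a finite index subgroup $P_0$ which fixes $X_P$ pointwise and embeds in a RAAG $R$, the same $R$ for all $P$. Then $P_0$ acts freely on $\cL_P$, with finitely many orbits of crossing pairs. So there are an equivariant map $\pi_P\colon\cL_P\to S^{(0)}$ and a constant $D\ge1$ such that crossing hyperplanes have images at most $D$ apart. Take $R'$ from Lemma~\ref{lem:sparse} with $r=3D$. For a type $w$ let $\kappa_w\colon S^{(0)}\to\Z/2$ count the hyperplanes of type $w$ separating a vertex from a base vertex. Let $R''\le R'$ be the finite index subgroup preserving all $\kappa_w$.

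Choose finite index subgroups $N_P\lhd P$ inside $P_0\cap R''$, and let $K$ be their normal closure in $G$. Since the $P$ are residually finite, the $N_P$ can avoid any finite set of nontrivial elements. By Dehn filling~\cite{Os} we may therefore assume that $\bar G=G/K$ is hyperbolic, that $K\cap P=N_P$, and that $K$ meets finite cube stabilizers trivially. By~\cite[Cor.~6.6]{GM1} and~\cite[Prop.~2.3]{EG} we may also assume that $\bar X=K\backslash X$ is a CAT(0) cube complex. Thus $\bar G$ is cubulated. Apply Lemma~\ref{lem:sep} to the hyperplanes of $\bar X$, with $M$ at least the diameter of every cusp. Choose the resulting $\bar G'$ torsion-free, and let $G'$ be its preimage. Then $G'$ acts freely on regular vertices, and $G'\cap Q=K\cap Q$ fixes $X_Q$ pointwise.

\begin{lem}\label{lem:good}
Crossing hyperplanes of $X$ lie in distinct $G'$--orbits. Let $Z$ be a cusp or a regular vertex, and let the carriers of $H$ and $H'$ meet $Z$. If a $G'$--translate of $H'$ equals (respectively, crosses) $H$, then so does a translate under $\Stab_{G'}(Z)$.
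\end{lem}
\begin{proof}
Lemma~\ref{lem:sep} gives the first statement, and shows that in the second the image $\bar H'$ equals (respectively, crosses) $\bar H$. Write $K_Z=\Stab_{G'}(Z)$. For $v\in Z$, the link of $\bar v$ is the quotient of the link of $v$ by $K_Z$, and $K_Z$ fixes $Z$. It follows that $Z$ embeds in $\bar X$ with locally convex, hence convex, image $\bar Z$.

Suppose that $v\in Z$ and that $\bar v$ lies in the carrier of $\bar H$. Then $v$ lies in the carrier of $H$. To see this, join $\bar v$ to the image of a vertex of $Z$ adjacent to $H$ by a path in both $\bar Z$ and the carrier of $\bar H$, and lift the ladder of squares along this path.

If $\bar H=\bar H'$, we thus find edges dual to $H$ and $H'$ at one vertex of $Z$ with the same image. They differ by an element of $K_Z$. If $\bar H$ and $\bar H'$ cross, the Helly property gives a square dual to both at a vertex of $\bar Z$. Lift it and apply the case of equality to its two hyperplanes.
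\end{proof}

\subsection{Extending the walls of a cusp}

Number the $G'$--orbits of cusps by an index $j$. Transport $S$ and $\pi_P$ to one cusp in each orbit by an element of $G$, and then to all cusps by $G'$. This gives $G'$--equivariant families $S_Q$ and $\pi_Q\colon\cL_Q\to S_Q^{(0)}$. Since $N_P\le R''$, types, remoteness and the $\kappa_w$ are well defined on each $S_Q$.

We build a $2$--complex $\widehat X$ from the $2$--skeleton of $X$. Replace each $X_Q$ by the $2$--skeleton of $X_Q\times S_Q$. Attach an edge dual to $H\in\cL_Q$ at $(v,\pi_Q(H))$ instead of at $v\in X_Q$. In a square dual to $H,H'$ which meets $X_Q$ only in a vertex, insert at that corner a geodesic from $\pi_Q(H)$ to $\pi_Q(H')$, chosen equivariantly. Edges in an $S_Q$ direction are \emph{vertical}, and the others are \emph{horizontal}. Every square of $X$ lifts and the $S_Q$ are simply connected, so $\widehat X$ is simply connected.

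If the $G'$--orbit $[H]$ of a hyperplane has a representative $H\in\cL_Q$ with $X_Q$ in the $j$-th orbit, its \emph{$j$--position} is the image of $\pi_Q(H)$ in $R'\backslash S$. By Lemma~\ref{lem:good} this is well defined, and orbits with crossing representatives have $j$--positions at most $D$ apart. Also, a hyperplane crossing a cusp of the $j$-th orbit has no $j$--position. Let $\mathcal S_{j,w}$ be the set of hyperplanes whose $j$--position is within $D$ of the type $w$.

\begin{lem}\label{lem:extend}
There is a finite index subgroup $G''\le G'$ with the following property. For each cusp $X_Q$ in the $j$-th orbit and each type $w$, there is a $G''$--invariant function $u\colon\widehat X^{(0)}\to\Z/2$ which changes along every vertical edge of type $w$ over $X_Q$. It changes only along vertical edges of type $w$ over cusps of the $j$-th orbit, and along horizontal edges dual to $\mathcal S_{j,w}$.
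\end{lem}
\begin{proof}
Generate an equivalence relation on $\widehat X^{(0)}$ as follows. Identify the endpoints of each edge along which $u$ may not change. Over cusps of the $j$-th orbit, also identify $(v,s)$ with $(v,s')$ when $\kappa_w(s)=\kappa_w(s')$. The vertices over $X_Q$ with $\kappa_w=i$ lie in one class $Y_i$. It suffices to find $G''\lhd G'$ of finite index with $Y_1\notin G''Y_0$. We can then take for $u$ the indicator function of $G''Y_0$. By normality only finitely many pairs $(Q,w)$ need to be considered.

Cut $\bar X$ along the images of $\mathcal S_{j,w}$, and let $\bar Y$ be the convex subcomplex spanned by the vertices in the component of $\bar X_Q$. Define a $G'$--invariant cochain $\theta$ on $X$. On an edge leaving a cusp $X_{Q'}$ of the $j$-th orbit and dual to $H$, it equals $\kappa_w(\pi_{Q'}(H))$. On other edges it is zero. Crossing members of $\cL_{Q'}$ outside $\mathcal S_{j,w}$ have the same value of $\kappa_w\pi_{Q'}$. So $\theta$ descends to a cocycle on $\bar Y$, say $\theta=\delta\sigma$. On $J=\Stab_{\bar G'}(\bar Y)$ we get a homomorphism $\vartheta(g)=\sigma\circ g-\sigma\in\Z/2$.

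Pull $\sigma$ back to the vertices of $\widehat X$ over $\bar Y$, and add $\kappa_w$ over the cusps of the $j$-th orbit. The resulting function is constant on equivalence classes, and differs on $Y_0$ and $Y_1$. So $gY_0=Y_1$ forces $\bar g\in J$ and $\vartheta(\bar g)=1$. The subgroup $\ker\vartheta$ acts cocompactly on $\bar Y$, hence is separable. Choose $G''$ with image meeting $J$ inside $\ker\vartheta$.
\end{proof}

\subsection{The embedding}

Define a RACG $W$ with two kinds of generators. The \emph{hyperplane letters} are the orbits $[H]$. The \emph{wall letters} are functions $u$ from Lemma~\ref{lem:extend}, one for each type and each $G''$--orbit of cusps. A wall letter for $(j,w)$ has as its only position the $j$--position $w$. Two distinct letters commute except in two cases:
\begin{itemize}
\item both are hyperplane letters, and they have no crossing representatives;
\item one is a wall letter, and they have $j$--positions more than $3D$ apart.
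\end{itemize}
Label each edge of $\widehat X$ by its hyperplane letter, if it is horizontal, and by all the wall letters which change along it.

The letters on any one cell commute. Its hyperplanes are equal or cross. If the cell lies in $X_Q\times S_Q$ with $X_Q$ in the $j$-th orbit, the only $j$--positions which occur are the types of its vertical edges, and these touch. Otherwise each $j$--position which occurs is within $D$ of the $j$--position of a hyperplane of the cell, so any two are within $3D$. Each letter occurs an even number of times around each $2$--cell. So reading labels along paths from a regular vertex $v_0$ to $gv_0$ defines a homomorphism $f\colon G''\to W$.

\begin{prop}\label{prop:embed}
The homomorphism $f$ is injective.
\end{prop}
\begin{proof}
Let $g\ne1$, and let $H_1,\dots,H_m$ be a maximal nested chain of hyperplanes separating $v_0$ from $gv_0$. Then $v_0$ and $gv_0$ lie in the carriers of $H_1$ and $H_m$, and the carriers of $H_i$ and $H_{i+1}$ share a vertex $z_i$.

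Any two edges of $\widehat X$ dual to $H_i$ are joined by a gallery of $2$--cells dual to $H_i$. So their endpoints on a given side are joined by a path whose letters differ from $[H_i]$ and commute with it. Build a path from $v_0$ to $gv_0$ as follows: cross $H_1$, follow such a path to the fiber over $z_1$, move vertically to the edge dual to $H_2$, cross it, and continue. Mark the letters $[H_i]$ on the crossing edges, writing a marked letter first on its edge.

If $[H_i]$ and $[H_{i+1}]$ do not commute, neither occurs between the two marks. Suppose that they are equal or commute. By Lemma~\ref{lem:good}, $z_i$ lies in a cusp $X_Q$, and $nH_{i+1}$ equals or crosses $H_i$ for some $1\ne n\in G'\cap Q$. Neither hyperplane is fixed by $n$, so both belong to $\cL_Q$. Also $d(\pi_Q(H_i),n\pi_Q(H_{i+1}))\le D$. Use the path of Lemma~\ref{lem:sparse} as the vertical path. On each of its marked edges, mark the wall letter belonging to $X_Q$. By remoteness, consecutive marked letters do not commute, and no marked letter occurs in the unmarked words next to it. Lemma~\ref{lem:chain} gives $f(g)\ne1$.
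\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem B]
By Proposition~\ref{prop:embed}, a finite index subgroup of $G$ embeds in a RACG.
\end{proof}

\begin{proof}[Proof of Theorem A]
A virtually special group embeds in some $R\wr\Sym(n)$, which acts properly and cocompactly on $S^n$. This action is semisimple, which proves one implication.

Conversely, let $G=F\rtimes_\phi\Z$ act properly by semisimple isometries on a complete CAT(0) space. The hypothesis passes to subgroups. We argue by induction on the rank of $F$, replacing $\phi$ by a power when convenient. By Theorem~\ref{thm:poly} we may assume that $\phi$ grows exponentially.

A subgroup of $F$ is \emph{polynomial} if an element of nonzero height normalizes it and acts on it with polynomial growth. The nontrivial maximal polynomial subgroups form a malnormal family $\mathcal H$ of finitely many conjugacy classes of finitely generated subgroups~\cite{Lev}. The group $G$ is hyperbolic relative to their mapping tori~\cite{DL}, which are virtually special by Theorem~\ref{thm:poly}.

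Suppose first that $F$ splits freely relative to $\mathcal H$. Choose a maximal $\phi$--periodic proper free factor system carrying $\mathcal H$, and write $F=B_1*\dots*B_k*F_s$ accordingly. The mapping tori of the $B_i$ are virtually special by induction. Since every automorphism of $F_2$ has a periodic conjugacy class, one of Cases 1--3 applies.

\smallskip
\emph{Case 1: $k+s\ge3$.} Relative to the $B_i$, the automorphism is fully irreducible and atoroidal. By~\cite{DK,DL}, in the form given in~\cite[\S3]{DKM}, $G$ is then hyperbolic relative to the mapping tori of the $B_i$ and acts relatively geometrically on a CAT(0) cube complex. Apply Theorem~B.

\smallskip
\emph{Case 2: $F=B_1*B_2$.} Then $G$ is an amalgam of the two mapping tori along an element of height one. Proposition~\ref{prop:cyclic} applies, with $\chi$ providing both (a) and (b).

\smallskip
\emph{Case 3: $F=B_1*\Z$.} Let $A$ be the mapping torus of $B_1$. Then $G=\langle A,x\mid xtx^{-1}=c\rangle$, where $x\in F$ and $t,c\in A$ have height one. Give $A$ the peripheral structure formed by the mapping tori of its maximal polynomial subgroups. If $t$ or $c$ is not parabolic, add the conjugacy class of the maximal cyclic subgroup it generates.

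The peripheral subgroups containing $t$ and $c$ are not conjugate. Otherwise, after multiplying $x$ by an element of $B_1$, both elements lie in $H\rtimes\langle t\rangle$ with $H$ polynomial or trivial. Writing $c=ht$ we get $txt^{-1}=h^{-1}x$. So $\langle H,x\rangle$ is polynomial, although it is not conjugate into $B_1$.

Now fill $A$ along deep characteristic finite index subgroups of the maximal polynomial subgroups. By~\cite{Os}, the quotient $\bar A$ is hyperbolic relative to two-ended groups, hence hyperbolic. The images of $t$ and $c$ lie in non-conjugate peripheral subgroups, so their nontrivial powers are not conjugate. Also $\bar A=\bar B_1\rtimes\Z$, where $\bar B_1$ is a long filling of $B_1$ with finite peripheral quotients, and so is hyperbolic. By the main theorem of~\cite{DKM}, a hyperbolic group of this form is cubulated. Heights prevent a power from being conjugate to its inverse. This is condition (b) of Proposition~\ref{prop:cyclic}. For (a), apply Lemma~\ref{lem:command} to $a=t$, $\mathcal B=\{c\}$ and a nontrivial germ in $D_\infty$, and pass to the translation subgroup. So $G$ is virtually special.

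\smallskip
\emph{Case 4: $F$ is one-ended relative to $\mathcal H$.} Since $F$ is hyperbolic relative to $\mathcal H$, it has a canonical JSJ tree~\cite[\S\S3--4]{GL}, on which $G$ acts. This tree is bipartite. One class of vertices has maximal parabolic or maximal cyclic stabilizers. The other class is non-elementary, and consists of rigid vertices and surface vertices. A power of $\phi$ is inner on each rigid vertex group. Such a group would be polynomial, hence parabolic, so there are no rigid vertices. Likewise the cyclic vertex groups are parabolic.

In a surface vertex group, the incident edge groups are boundary subgroups, and all parabolic elements are peripheral. So the monodromy has no periodic non-peripheral curve, and by Thurston's theorem its mapping torus is a finite volume hyperbolic $3$--manifold. Thus $G$ is a graph of groups in which polynomial mapping tori are glued to hyperbolic $3$--manifold groups along cusp subgroups $\Z^2$. After passing to finite index, the manifolds are orientable.

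Each manifold group acts relatively geometrically on a CAT(0) cube complex~\cite[\S3]{EG}. For an incident edge $e$, let $X_e$ be the corresponding cusp in the sense of section~\ref{sec:rel}. Choose $n$ so that each $nG_e$ fixes $X_e$ pointwise. There is a characteristic finite index subgroup $F_0\le F$ with $F_0\cap G_e\le nG_e$ for all $e$. Since $G/F_0$ is virtually cyclic, some finite index $G'\lhd G$ satisfies $G'\cap G_e\le nG_e$ for all $e$.

At each polynomial vertex $v$ of the tree, place a wedge of copies of the $X_e$, one for each $G'_v$--orbit of incident edges, with trivial $G'_v$--action. Glue each adjacent cube complex to this wedge along its cusp, equivariantly. We obtain a tree of CAT(0) cube complexes glued along convex subcomplexes, hence a CAT(0) cube complex. The action of $G'$ on it is cocompact. The cubes of the wedge at $v$ have stabilizer $G'_v$, and all other stabilizers are as in the manifold groups. So the action is relatively geometric, and Theorem~B applies.
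\end{proof}

\begin{proof}[Proof of Corollary A]
Proper cocompact actions are semisimple, so Theorem~A applies. RAAGs are linear over $\Z$ and residually torsion-free nilpotent. The proper action on $S^n$ above is free because $G$ is torsion-free.
\end{proof}

\section{Construction of balanced weights}\label{sec:weights}

We now prove Proposition~\ref{prop:weights}. The balance conditions become linear equations over a ring of Laurent polynomials. We find positive solutions locally on $(0,\infty)$, patch them together, and apply P\'olya's theorem. This local-to-global approach to positivity is that of~\cite{EMT}.

\subsection{The equations}

By the Flat Torus Theorem~\cite[II.7.1]{BH}, squared translation length is a positive definite quadratic form $Q_u$ on $G_u$. The group $G_v$ preserves the splitting $\operatorname{Min}(t_v)=Y_v\times\R$ and acts on $\R$ by translations~\cite[II.6.8]{BH}. This gives a homomorphism $\lambda_v\colon G_v\to\R$ with
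\[
\lambda_v(g)=Q_u(g,t_v)\qquad\text{for }g\in G_u\text{ and }e=(u,v).
\]
These are integral linear conditions on $(Q_u,\lambda_v)$, and positive definiteness is open. So we may replace the $Q_u$ and $\lambda_v$ by integral solutions with $Q_u(a_u)\ge2$. Put $q_v=\lambda_v(t_v)$ and $y_e=2\lambda_v(b_e)$. For edges $e=(u,v)$ and $e'=(u,v')$ with $\Delta=k_{e'}-k_e$, we have
\begin{equation}\label{eq:quad}
q_{v'}=q_v+\Delta y_e+\Delta^2Q_u(a_u).
\end{equation}

Put $A_{u,y}(z)=\sum_x\mu_u(x,y)z^x$. The family is balanced if and only if
\begin{equation}\label{eq:sys}
\sum_yA_{u,y}z^{k_ey}=N_v,\qquad\sum_yy\,A_{u,y}z^{k_ey}=h_v(b_e)\qquad\text{for all }e=(u,v),
\end{equation}
for some Laurent polynomials $N_v$ and homomorphisms $h_v$ from $F_v$ to the Laurent polynomials. We let $y$ range over a finite set $Y\subset\frac1m\Z$ and work over $\Lambda=\Q[z^{\pm1/m}]$. At the end we multiply $x$ and $y$ by $m$. A solution is \emph{positive} at $z$ if all $A_{u,y}(z)>0$.

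\subsection{Large $z$}

Try $N_v=z^{q_v}$, $h_v=2z^{q_v}\lambda_v$ and
\[
A_{u,y_e\pm1}=w_{e,\pm}\,z^{q_v-k_e(y_e\pm1)},
\]
with all other $A_{u,y}$ zero. The indices $y_e\pm1$ at $u$ are distinct. Divide the equations for $e'$ by $z^{q_{v'}}$. By~\eqref{eq:quad}, an edge $e\ne e'$ contributes the powers $z^{\pm\Delta-\Delta^2Q_u(a_u)}=O(1/z)$. So as $z\to\infty$ the system tends to the nonsingular system
\[
w_{e,+}+w_{e,-}=1,\qquad(y_e+1)w_{e,+}+(y_e-1)w_{e,-}=y_e,
\]
whose solution is $w_{e,\pm}=\frac12$. Fix $z_0>1$ such that on $[z_0,\infty)$ the system has bounded inverse and $w_{e,\pm}>\frac14$.

Given any finite $Y$ containing all the $y_e\pm1$, set the remaining $A_{u,y}$ equal to $z^{-L}$ with $L$ large, and solve again. After clearing denominators we get a solution $a^\infty$ over $\Lambda$ which is positive on $[z_0,\infty)$ and satisfies
\begin{equation}\label{eq:deg}
\deg\big(A_{u,y_e+1}z^{k_e(y_e+1)}\big)=\deg N_v .
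\end{equation}
If $Y=-Y$, the symmetry $(x,y)\mapsto(-x,-y)$ turns $a^\infty$ into a solution $a^0$ which is positive on $(0,1/z_0]$.

\subsection{Bounded $z$}

Let $I=[1/(2z_0),2z_0]$ and write $z=\exp s$. Let $\ell$ be the centered Gaussian random element of $\Hom(G_u,\R)$ with covariance $Q_u$. Define a measure on $\R$ by
\[
\nu_{u,s}(dy)=\mathbb E\big[z^{\ell(t_u)};\ \ell(a_u)\in dy\big].
\]
For $e=(u,v)$ we then have
\[
\int z^{k_ey}\,d\nu_{u,s}=\exp(s^2q_v/2),\qquad\int y\,z^{k_ey}\,d\nu_{u,s}=s\exp(s^2q_v/2)\,\lambda_v(b_e).
\]
So these measures solve~\eqref{eq:sys} with integrals in place of sums. We must discretize them.

Let $V_s$ be the space of solutions $f(y)$ of $\prod_e(d/dy-sk_e)^2f=0$, where $e$ runs over the edges at $u$. It contains the integrands above, and has a basis depending continuously on $s$, including at $s=0$. Integration against $\nu_{u,s}$ is strictly positive on the nonzero nonnegative members of $V_s$. So it lies in the interior of the convex cone in $V_s^*$ spanned by the evaluations at finitely many rational points.

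This condition is open in $s$, so one finite set $Y\subset\Q$ works for all $u$ and all $z\in I$. Enlarge it so that $Y=-Y\subset\frac1m\Z$ and $Y$ contains $0$, $1/m$ and all $y_e\pm1$. An interior point of the cone is a strictly positive combination of all the evaluations on $Y$. A partition of unity now gives a continuous real solution of~\eqref{eq:sys} which is positive on $I$.

The solutions over the principal ideal domain $\Lambda$ form a direct summand of the free module of unknowns. A basis of this summand is independent at every $z>0$, and spans the real solutions at all but finitely many $z$. By continuity, our solution is a combination of this basis with continuous coefficients. Approximating the coefficients by polynomials gives a solution $b$ over $\Lambda$ which is positive on $I$. Adding its mirror image, we may assume that $b$ is symmetric.

\subsection{Patching}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
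Choose a rational $\rho$ with $z_0<\rho<2z_0$, and consider the symmetric solution
\[
a=z^Ma^\infty+z^{-M}a^0+\rho^Mb
\]
for a large integer $M$. On $[1/z_0,z_0]$ the last term dominates. On $[z_0,2z_0]$ the first and last terms are positive and the middle one is negligible. On $[2z_0,\infty)$ the first term dominates. By symmetry $a$ is positive on all of $(0,\infty)$, and it still satisfies~\eqref{eq:deg}.

P\'olya's theorem says that if a polynomial $p(w)$ is positive on $[0,\infty)$, then all coefficients of $(1+w)^np(w)$ are positive for large $n$. Multiply $a$ by $(z^{1/m}+2+z^{-1/m})^n$ with $n$ large. Each $A_{u,y}$ then has positive coefficients at all exponents in $\frac1m\Z$ between its lowest and its highest, and this range contains any prescribed interval around $0$. Clear denominators, multiply $x$ and $y$ by $m$, and put $\tau_v=mq_v$.

The resulting family is balanced and symmetric. It satisfies (i), because $Y$ does not depend on $n$. By~\eqref{eq:deg}, every positive level occurring at $e$ is attained by an atom with $y=m(y_e+1)$. For such an atom and any other edge $e'=(u,v')$, equation~\eqref{eq:quad} gives
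\[
(\xi'-\tau_{v'})-(\xi-\tau_v)=m\big(\Delta-\Delta^2Q_u(a_u)\big)<0 ,
\]
which is (ii).
\end{proof}

\section{Open questions}

Our embeddings come from repeated passage to finite covers, and the fibration is used throughout section~5. This suggests two questions.

\begin{que}
Does every CAT(0) free-by-cyclic group virtually embed in a RAAG whose dimension is bounded in terms of the rank of the fiber?
\end{que}

\begin{que}
Is every CAT(0) mapping torus of an automorphism of a compact special group virtually special?
\end{que}

\end{document}
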